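\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Mtheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rl}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left[ #1 \right]}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Var}{Var}
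\DeclareMathOperator{\Vol}{Vol}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Ginzburg--Landau fields away from critical coupling]{On the concentration of Ginzburg--Landau fields away from critical coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ginzburg--Landau equations, nonminimal solutions, rectifiability, bifurcation theory}
\subjclass[2020]{35Q56, 49Q15, 53C07, 58E15}

\begin{document}

\begin{abstract}
At critical coupling, Ginzburg--Landau fields on a closed manifold concentrate on minimal varifolds of codimension two, by a theorem of Pigati and Stern. The estimate behind their monotonicity formula fails at every other coupling. We replace monotonicity by an entropy inequality. For $\frac16 < \kappa^2 < \frac32$ and in every dimension, we prove that arbitrary solutions with the natural energy bound concentrate on a compact rectifiable set of codimension two, which is in equilibrium under a uniformly elliptic tension. The tension can be anisotropic: for every type II coupling, we use bifurcation to construct solutions that concentrate on a submanifold which is not minimal. The method also extends Bethuel's rectifiability theorem for vector-valued Allen--Cahn equations from dimension two to all dimensions.
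\end{abstract}

\maketitle

\section{Introduction}

Fix a closed, connected Riemannian manifold $(X, g)$ of dimension $N$, a Hermitian line bundle $\cL \to X$, and constants $\tau, \kappa > 0$. We write a unitary connection locally as $\nabla = \rd - i A$ and put $F = \rd A$. The \emph{Ginzburg--Landau energy} of $\nabla$ and a section $\phi$ is
\[
	\cE_{\tau, \kappa} (\nabla, \phi) = \frac12 \int_X \Big( |F|^2 + |\nabla \phi|^2 + \tfrac{\kappa^2}{2} (\tau - |\phi|^2)^2 \Big) \vol_g ,
\]
and its critical points solve the \emph{Ginzburg--Landau equations}
\begin{equation}
	\rd^* F = \Im (\bar\phi \, \nabla \phi), \qquad \nabla^* \nabla \phi = \kappa^2 (\tau - |\phi|^2) \phi . \label{eq:gl}
\end{equation}
All solutions below are smooth. The coupling is called \emph{critical} if $\kappa^2 = \frac12$, of \emph{type I} if $\kappa^2 < \frac12$, and of \emph{type II} if $\kappa^2 > \frac12$.

\smallskip

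Nagy and Oliveira \cite{NO1} produced nonminimal solutions for arbitrary $\kappa$ by bifurcation from $\phi = 0$, with $\kappa^2 \tau$ near an eigenvalue of a connection Laplacian; see also \cite{NO2}. Much of the geometric interest in nonminimal solutions comes from the opposite regime, $\tau \to \infty$. At critical coupling, Pigati and Stern \cite{PS} proved that solutions of energy $O(\tau)$ concentrate on a stationary integral varifold of codimension two. This has grown into a gauge theoretic approach to minimal submanifolds, with a $\Gamma$-convergence theorem \cite{PPS}, converse constructions \cite{BdP,DP1}, and a regularity theory \cite{DHP}.

\smallskip

The theorem of \cite{PS} rests on a pointwise upper bound for the \emph{discrepancy} $|F|^2 - \frac{\kappa^2}{2} (\tau - |\phi|^2)^2$, which makes the energy of a ball of radius $r$, divided by $r^{N-2}$, almost monotone. At any other coupling the discrepancy changes sign, already for a planar vortex. Without monotonicity it is not clear that a zero of $\phi$ costs a definite amount of energy on macroscopic scales, or that the limit has codimension two. The same obstacle separates the scalar Allen--Cahn equation \cite{HT} from its vector-valued version, where Bethuel \cite{B} overcame it in dimension two. We know of no earlier concentration theorem for general solutions of \eqref{eq:gl} with $N \geq 3$ and fixed noncritical coupling.

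\medskip

\subsection*{Summary of main results}

To a solution of \eqref{eq:gl} we attach its normalized energy measure and its vortex set,
\[
	\mu = \tau^{-1} \Big( |F|^2 + |\nabla \phi|^2 + \tfrac{\kappa^2}{2} (\tau - |\phi|^2)^2 \Big) \vol_g, \qquad Z = \big\{ |\phi|^2 \leq \tfrac{\tau}{2} \big\} .
\]
The first theorem assumes no minimality, stability, or bound on multiplicities.

\begin{Mtheorem}
\label{M1}
Let $N \geq 3$ and $\frac16 < \kappa^2 < \frac32$, so that
\[
	\gamma := \frac{2 \, |2 \kappa^2 - 1|}{2 \kappa^2 + 1} < 1 .
\]
Put $m = N - 2$. There is $c = c (X, g, \kappa) > 0$ such that the following holds for every sequence of solutions of \eqref{eq:gl} with $\tau_i \to \infty$ and $0 < \cE_{\tau_i, \kappa} \leq \Lambda \tau_i$, where $\Lambda$ is any constant. Write $\eps_i = \tau_i^{-1/2}$.
\begin{enumerate}
	\item For all large $i$, all $x \in Z_i$, and all $r \in [\eps_i, 1]$,
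	\[
		\int_X e^{- \dist (x, \cdot) / r} \, \rd \mu_i \geq c \, r^m .
	\]
	\item Along a subsequence, $Z_i$ converges in the Hausdorff distance to a nonempty, compact, countably $m$-rectifiable set $\Sigma$ with $\cH^m (\Sigma) < \infty$, and
	\[
		\mu_i \rightharpoonup \theta \, \cH^m \res \Sigma, \qquad \theta \geq c .
	\]
	\item There is a measurable field of symmetric endomorphisms $S_x$ of $T_x \Sigma$, with $S \leq 1$ and $\tr (1 - S) \leq \gamma$, such that for every smooth vector field $Y$ on $X$,
	\[
		\int_\Sigma \langle S, \nabla Y \rangle \, \theta \, \rd \cH^m = 0 .
	\]
\end{enumerate}
\end{Mtheorem}

We call $S$ the \emph{tension}. Its eigenvalues lie in $[1 - \gamma, 1]$. At critical coupling $S = 1$, and (3) is the stationarity proved in \cite{PS}. If $N = 3$, then $S$ is a scalar and $S \theta \, \cH^1 \res \Sigma$ is a stationary varifold. By \cite{AA}, $\Sigma$ then consists of geodesic arcs and a closed set of length zero. In any dimension, the second fundamental form of a smooth piece of $\Sigma$ has zero trace against $S$.

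\smallskip

One might expect that $S = 1$ always, so that $\Sigma$ is minimal. This is false.

\begin{Mtheorem}
\label{M2}
Let $N \geq 4$ and $\kappa^2 > \frac12$. There are a metric and a line bundle on the $N$-torus, and solutions of \eqref{eq:gl} with $\tau_i \to \infty$ and $\cE_{\tau_i, \kappa} = O (\tau_i)$, whose vortex sets converge to, and whose energy concentrates on, a smooth embedded $(N-2)$-torus with nowhere vanishing mean curvature.
\end{Mtheorem}

Thus the minimality conclusion of \cite{PS} fails for type II couplings arbitrarily close to the critical one. The proof of Main Theorem~\ref{M1} also removes the restriction to dimension two from the rectifiability theorem of \cite{B}.

\begin{Mtheorem}
\label{M3}
Let $N \geq 2$, and let $W \colon \rl^k \to [0, \infty)$ be smooth, with finitely many zeros, all nondegenerate. Let $u_i \colon X \to \rl^k$ be uniformly bounded solutions of $\eps_i^2 \Delta u_i = DW (u_i)$ with $\eps_i \to 0$, and suppose that the measures
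\[
	\mu_i = \big( \eps_i |\rd u_i|^2 + 2 \eps_i^{-1} W (u_i) \big) \vol_g
\]
are nonzero and uniformly bounded. Put $Z_i = \{ \dist (u_i, W^{-1} (0)) \geq r_0 \}$ for a small $r_0 > 0$. Then conclusions \textup{(1)--(3)} of Main Theorem~\ref{M1} hold with $m = N - 1$, for some $c > 0$ and $\gamma < 1$.
\end{Mtheorem}

\begin{remark}
We do not claim that the interval for $\kappa$ in Main Theorem~\ref{M1} is optimal, and we prove no quantization of $\theta$. Whether $\Sigma$ must be minimal for type I couplings and $N \geq 4$ is left open. Main Theorem~\ref{M2} uses the recent nondegeneracy theorem \cite{ND} for the vortex of degree two; the other two theorems do not.
\end{remark}

Our substitute for monotonicity has two parts. First, a bound for the \emph{averaged} discrepancy confines all averages of the stress tensor to a convex set of matrices of rank at least $N-2$. Second, a divergence constraint with values in such a set forces a measure to be $(N-2)$-dimensional in the sense of entropy, with an error that does not grow with the number of scales (Theorem~\ref{thm:entropy}).

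The second part belongs to an established circle of ideas. Testing a divergence constraint against a Newtonian potential goes back to Allard \cite{A}. The principle that nondegenerate values prevent concentration appears in \cite{DR,ADHR,Se,DPR}, in the anisotropic Michael--Simon inequality of \cite{DP2}, and in recent work of Gennaioli and Rindler on the vanishing mass conjecture. Summing entropy over scales follows \cite{HS}, and the martingale point of view follows \cite{ASW}. We prove the inequality we need in full.

\medskip

\subsection*{Organization of the paper}
Section~\ref{sec:GL} contains the estimates specific to \eqref{eq:gl}. The entropy inequality is proved in Section~\ref{sec:entropy}. Section~\ref{sec:concentration} combines the two to give Main Theorems~\ref{M1} and~\ref{M3}. In Section~\ref{sec:bifurcation} we prove Main Theorem~\ref{M2}.

\bigskip

\section{Ginzburg--Landau fields at large \texorpdfstring{$\tau$}{tau}}
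\label{sec:GL}

Put $\eps = \tau^{-1/2}$, $\lambda = 2 \kappa^2$, and $u = \eps \phi$. In this section norms, derivatives, and integrals refer to the metric $\tau g$, unless $g$ is indicated. Our sign convention is $\Delta = - \rd^* \rd$ on functions. Define
\[
	\rho = |u|^2, \quad w = \tfrac12 (1 - \rho), \quad f = |F|, \quad e = |\nabla u|^2 + f^2 + \lambda w^2, \quad \xi = f^2 - \lambda w^2 .
\]
Then $\mu = \eps^{-2} e \, \vol_g$ and $Z = \{ \rho \leq \frac12 \}$. The equations become $\rd^* F = \Im (\bar u \nabla u)$ and $\nabla^* \nabla u = \lambda w u$. They imply
\begin{equation}
	\Delta w = \lambda \rho w - |\nabla u|^2, \label{eq:w}
\end{equation}
and $0 \leq w \leq \frac12$ by the maximum principle.

Let $K$ be the nonnegative symmetric endomorphism with $\langle K Y, Y \rangle = |\nabla_Y u|^2 + |\iota_Y F|^2$. The \emph{stress tensor} is $T = e - 2 K$, and
\begin{equation}
	\tr K = |\nabla u|^2 + 2 f^2 = e + \xi . \label{eq:trK}
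\end{equation}
The functional $E = \int e$ is invariant under diffeomorphisms acting on both the field and the metric. Hence, for any pair $U = (\nabla, u)$ and any vector field $Y$,
\begin{equation}
	E' (U) (\iota_Y F, \nabla_Y u) = - \int \langle T, \nabla Y \rangle . \label{eq:inner}
\end{equation}
In particular $\Div T = 0$ for solutions.

\begin{lemma}
\label{lem:caccioppoli}
For every $\lambda > 0$, every solution, and every Lipschitz function $\vartheta$ vanishing on $Z$,
\[
	\int \vartheta^2 e \leq C (\lambda) \int |\rd \vartheta|^2 e .
\]
\end{lemma}

\begin{proof}
Outside $Z$ let $j = \rho^{-1} \Im (\bar u \nabla u)$. Then $\rd j = - F$, $\rd^* F = \rho j$, and $|\nabla u|^2 = \rho^{-1} |\rd w|^2 + \rho |j|^2$. Test $\rd^* F = \rho j$ with $\vartheta^2 j$, test \eqref{eq:w} with $\vartheta^2 w$, and add:
\[
	\int \vartheta^2 \big( \rho |j|^2 + f^2 + |\rd w|^2 + \lambda \rho w^2 - w |\nabla u|^2 \big) \leq 2 \int |\vartheta| |\rd \vartheta| \big( f |j| + w |\rd w| \big) .
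\]
Outside $Z$ we have $\rho > \frac12$ and $w < \frac14$. So the left side is at least $\frac14 \int \vartheta^2 e$ and the right side is at most $C \int |\vartheta| |\rd \vartheta| e$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

Taking $\vartheta = 1$ shows that $Z \neq \emptyset$ whenever the energy is positive.

\smallskip

For the rest of the section, assume that $\frac13 < \lambda < 3$, that $\cE_{\tau, \kappa} \leq \Lambda \tau$, and that $\tau$ is large. Then $\Vol_g (Z) \leq C \Lambda \eps^2$. In particular $u \not\equiv 0$, so $L = - \Delta + \rho$ has a positivity preserving inverse. Set
\[
	P = L^{-1} (\rho w), \qquad G = w + (\lambda - 1) P, \qquad v = (f - G)_+ .
\]
Comparison with constants gives $0 \leq P \leq \frac12$. By \eqref{eq:w}, $L G = |\nabla u|^2$, and thus $0 \leq G \leq \frac32$.

\begin{lemma}
\label{lem:pointwise}
We have $L v \leq C \eps^2 f$ weakly, and $\| v \|_\infty \to 0$ as $\eps \to 0$. Moreover, for small $\eps$, every unit ball centered on $Z$ has energy $\int e \geq c (N, \lambda) > 0$.
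\end{lemma}

\begin{proof}
Differentiating the equation for $F$ gives $\rd \rd^* F + \rho F = \Im (\overline{\nabla u} \wedge \nabla u)$, and the right side has norm at most $|\nabla u|^2$. The curvature of $\tau g$ is $O (\eps^2)$. By the Weitzenb\"ock formula and Kato's inequality, $L f \leq |\nabla u|^2 + C \eps^2 f$. Hence $L v \leq C \eps^2 f$.

Let $\zeta = \eps^2 L^{-1} 1$, which solves $- \Delta_g \zeta + \eps^{-2} \rho \zeta = 1$. Fix $M > 0$. If $\eps^{-2} \geq 2 M$, then $(- \Delta_g + M) \zeta \leq 1 + M 1_Z \zeta$. Since $(- \Delta_g + M)^{-1}$ maps $L^N$ to $L^\infty$,
\[
	\| \zeta \|_\infty \leq M^{-1} + C_M \Vol_g (Z)^{1/N} \| \zeta \|_\infty .
\]
As $M$ is arbitrary, $\| \zeta \|_\infty \to 0$. Now $v \leq C \| f \|_\infty \zeta$ and $f \leq \frac32 + v$. Therefore $f \leq 2$ for small $\eps$, and $\| v \|_\infty \to 0$.

Since $F$ and $u$ are bounded, $W^{2, p}$ estimates in a local Coulomb gauge give $|\nabla u| \leq C (N, \lambda)$. So $w \geq \frac18$ on a ball of definite radius around each point of $Z$.
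\end{proof}

The next lemma replaces the pointwise discrepancy bound of \cite{PS}.

\begin{lemma}
\label{lem:discrepancy}
Let $\gamma = 2 |\lambda - 1| / (\lambda + 1)$. For each $\gamma' > \gamma$ there is $\eta = \eta (\lambda, \gamma') > 0$ such that, for all small $\eps$ and all positive $\vartheta \in C^2 (X)$ with $|\Delta \vartheta| \leq \eta \vartheta$,
\[
	2 \int \vartheta \xi \leq \gamma' \int \vartheta e .
\]
\end{lemma}

\begin{proof}
Write $\av{h} = \int \vartheta h$, so that $|\av{\Delta h}| \leq \eta \av{|h|}$. Below, $o(1)$ tends to zero with $\eta + \eps$, uniformly in $\vartheta$ and in the solution.

\emph{Step 1: reduction to $G$.} From $\Delta P = \rho (P - w)$ and $\rho + 2 w = 1$ we get $P = \Delta P + \rho w + 2 w P \leq \Delta P + 2 w$. Thus, for small $\eta$,
\begin{equation}
	\av{P} \leq 3 \av{w} . \label{eq:P}
\end{equation}
In particular $\av{G^2} \leq C \av{w}$. By Lemma~\ref{lem:pointwise} and $v \leq f$,
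\[
	v^2 = \rho v^2 + 2 w v^2 \leq \tfrac12 \Delta (v^2) + C \eps^2 f^2 + o(1) w
\]
weakly, so $\av{v^2} \leq o(1) \av{f^2 + w}$. Together with $f \leq G + v$, this gives first $\av{f^2} \leq C \av{w}$ and then
\begin{equation}
	\av{f^2} \leq \av{G^2} + o(1) \av{w} . \label{eq:fG}
\end{equation}

\emph{Step 2: we claim that}
\begin{equation}
	\av{\xi} \leq \big( \tfrac12 c_\lambda + o(1) \big) \av{w}, \qquad c_\lambda = \begin{cases} 1 - \lambda, & \lambda \leq 1, \\ \lambda (\lambda - 1), & \lambda > 1 . \end{cases} \label{eq:xi}
\end{equation}
If $\lambda \leq 1$, then $G \leq w \leq \frac12$, and \eqref{eq:xi} follows from \eqref{eq:fG}.

Let $1 < \lambda < 3$. The function $b = 1 - 2 P$ takes values in $[0, 1]$ and solves $\Delta b = \rho (b - \rho)$. Consider
\[
	\cN (\rho, b) := (w + 2 P)^2 - 3 (w + w^2) = \tfrac12 \big( 3 \rho - 6 b - \rho^2 + 2 \rho b + 2 b^2 \big) .
\]
Expanding both sides verifies the identity
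\[
	3 \rho (\rho - b) - 2 b \, \cN (\rho, b) = (3 + b) (\rho - b)^2 + 3 b^2 (1 - b),
\]
whose right side is nonnegative. Put $\beta = \sqrt{\eta} \leq \frac12$ and $b_\beta = \max (b, \beta)$. We have $\partial_b \cN \geq - 3$ and $0 \leq b_\beta - b \leq 4 \beta P$. Hence
\[
	\cN (\rho, b) \leq \cN (\rho, b_\beta) + 12 \beta P \leq \frac{3 \rho (\rho - b)}{2 b_\beta} + 12 \beta P \leq \tfrac32 \Delta \chi (b) + 12 \beta P ,
\]
where $\chi (b) = \int_b^1 \rd s / \max (s, \beta)$. The last step uses the convexity of $\chi$ and the equation for $b$. Since $0 \leq \chi (b) \leq 2 P / \beta$, we obtain from \eqref{eq:P} that
\begin{equation}
	\av{(w + 2 P)^2} \leq 3 \av{w + w^2} + o(1) \av{w} . \label{eq:endpoint}
\end{equation}
Now $G = \frac{3 - \lambda}{2} w + \frac{\lambda - 1}{2} (w + 2 P)$ and $\frac{3 - \lambda}{2} + \frac{3 (\lambda - 1)}{2} = \lambda$. By the Cauchy--Schwarz inequality,
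\[
	G^2 \leq \lambda \Big( \frac{3 - \lambda}{2} w^2 + \frac{\lambda - 1}{6} (w + 2 P)^2 \Big) .
\]
With \eqref{eq:endpoint} and \eqref{eq:fG}, this proves \eqref{eq:xi}.

\emph{Step 3.} By \eqref{eq:w}, $e = \lambda w + \xi - \Delta w$. As $\xi \geq - \frac{\lambda}{2} w$, this gives $\av{w} \leq C \av{e}$. It also gives
\[
	\av{2 \xi - \gamma e} \leq (2 - \gamma) \av{\xi} - \gamma \lambda \av{w} + o(1) \av{w} .
\]
In both cases of \eqref{eq:xi} we have $(2 - \gamma) c_\lambda = 2 \gamma \lambda$. So the right side is at most $o(1) \av{e}$.
\end{proof}

\bigskip

\section{An entropy inequality}
\label{sec:entropy}

For a Borel probability measure $\nu$ on $\rl^n$, let
\[
	H_\eps (\nu) = - \sum_I \nu (I) \log \nu (I) \in [0, \infty],
\]
where $I$ runs over the half-open cubes of the grid $\eps \Z^n$. The divergence of a matrix-valued measure is taken along rows, and $\| \cdot \|$ denotes total variation.

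\begin{theorem}
\label{thm:entropy}
Let $\cK$ be a compact convex set of real $n \times n$ matrices, all of rank at least $m \geq 1$. There is $C = C (\cK, m)$ with the following property. If $\nu$ is a probability measure on $\rl^n$, $A \colon \rl^n \to \cK$ is Borel, and $\| \Div (A \nu) \| \leq 1 / r$, then for every $\eps > 0$,
\[
	H_\eps (\nu) \geq m \log (r / \eps) - C .
\]
\end{theorem}

We split $\nu$ into pieces at a bounded cost in entropy. Either half of the mass reaches the scale $\eps$, or the variance of $A$ drops by a definite amount. Write $\bar A = \int A \, \rd \nu$ and $\Var_\nu = \int |A - \bar A|^2 \, \rd \nu$.

\begin{lemma}
\label{lem:split}
Let $r = 1$ and $\eps < 1$. There are a countable smooth partition of unity $(\varphi_j)$ on $\rl^n$ and numbers $\ell_j \geq \eps$ with the following properties, where
\[
	p_j = \int \varphi_j \, \rd \nu, \qquad \nu_j = \varphi_j \nu / p_j, \qquad \bar A_j = \int A \, \rd \nu_j ,
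\]
indices with $p_j = 0$ are omitted, and $C$ depends only on $\cK$ and $m$. Call $j$ \emph{small} if $\ell_j \leq 2 \eps$ and \emph{large} otherwise.
\begin{enumerate}
	\item[(a)] $p_j \leq C \ell_j^m$, and $\ell_j \leq \frac12$ for large $j$.
	\item[(b)] Each cube of side $\eps$ meets the supports of at most $C$ of the $\varphi_j$.
	\item[(c)] $\sum_j p_j \ell_j \| \Div (A \nu_j) \| \leq C$.
	\item[(d)] Either $p := \sum_{j \ \mathrm{small}} p_j \geq \frac12$, or $V := \sum_j p_j |\bar A_j - \bar A|^2 \geq 1 / C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By convexity $\bar A \in \cK$, and by compactness its $m$-th singular value is bounded below. So there are $m \times n$ matrices $\pi$ and $R$, with $\pi \pi^\top = 1$ and $|R| \leq C$, such that $R \bar A \pi^\top = 1$. Let $\sigma = \pi_* \nu$, a probability measure on $\rl^m$. We use two parameters, $\eta \leq \frac{1}{100}$ small and $M$ large. Until they are fixed, constants do not depend on them.

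\emph{The partition.} The set
\[
	\Omega = \{ x \in \rl^m : \sigma (B_s (x)) > M s^m \text{ for some } s > 0 \}
\]
is open, and $|\Omega| \leq C / M$ by the Vitali covering lemma. Hence $D (x) := \dist (x, \rl^m \setminus \Omega) \leq C M^{-1/m}$, which we may assume is at most $1$. The function $\ell = \max (\eps, \eta D)$ is $\eta$-Lipschitz. Take a maximal disjoint family of balls $B (x_j, \ell_j / 10)$ with $\ell_j = \ell (x_j)$, and let $B_j = B (x_j, \ell_j)$. The balls $\frac12 B_j$ cover $\rl^m$, and the balls $2 B_j$ have bounded overlap. Choose a smooth partition of unity subordinate to $(B_j)$, with gradients at most $C / \ell_j$, and compose it with $\pi$ to obtain $(\varphi_j)$.

There is a point outside $\Omega$ within distance $\ell_j / \eta$ of $x_j$. Therefore
\begin{equation}
	p_j \leq \sigma (B_j) \leq M (2 \ell_j / \eta)^m . \label{eq:pj}
\end{equation}
This gives (a), once $\eta$ and $M$ are fixed. Property (b) follows from $\ell_j \geq \eps$ and the bounded overlap. Since $\ell_j \leq 1$, the sum in (c) is at most $\| \Div (A \nu) \| + C \sum_j \sigma (B_j) \leq C$.

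\emph{A test field.} Let $\psi$ be the convolution of $1_\Omega$ with a standard mollifier supported in the ball of radius $\eps / (2 \eta)$. Let $Y$ be the gradient of the Newtonian potential of $\psi$, so that $\Div Y = \psi$. From $0 \leq \psi \leq 1$, $\int \psi \leq C / M$, and Plancherel's theorem,
\begin{equation}
	\| Y \|_\infty \leq C M^{-1/m}, \qquad \int |DY|^2 = \int \psi^2 \leq C / M . \label{eq:Y}
\end{equation}
Fix $x$ and put $t = \ell (x) / \eta = \max (\eps / \eta, D (x))$. On $B_{t/2} (x)$, either $\psi = 1$, or $t = \eps / \eta$ is the scale of mollification. In both cases $|D^k \psi| \leq C t^{-k}$ there for $k \leq 2$. Split $\psi$ into a part supported in this ball and a bounded part supported outside $B_{t/4} (x)$. The third derivatives of the Newtonian kernel are $O (|x|^{-m-1})$, so we obtain $|D^2 Y (x)| \leq C / t$. Consequently
\begin{equation}
	|DY - DY (x_j)| \leq C \eta \quad \text{on } B_j . \label{eq:osc}
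\end{equation}
Also $DY$ is bounded, because $D \psi \in L^1 \cap L^\infty$. By \eqref{eq:pj}, \eqref{eq:Y}, and \eqref{eq:osc},
\begin{equation}
	\sum_j p_j |DY (x_j)|^2 \leq C M \eta^{-m} \int |DY|^2 + C \eta^2 \leq C \eta^{-m} . \label{eq:L2}
\end{equation}

\emph{Proof of} (d). Test $\Div (A \nu)$ with the bounded field $y \mapsto R^\top Y (\pi y)$. This gives
\[
	\Big| \int \langle R A \pi^\top, DY \circ \pi \rangle \, \rd \nu \Big| \leq C M^{-1/m} .
\]
Write $R A \pi^\top = 1 + R (A - \bar A) \pi^\top$. The first summand contributes $\int \psi \, \rd \sigma$. This is at least $1 - p$, because $\psi = 1$ on $B_j$ when $j$ is large. In the second summand, insert the partition of unity and use \eqref{eq:osc} and \eqref{eq:L2}. We find
\[
	1 - p \leq C M^{-1/m} + C \eta + C \sum_j p_j |\bar A_j - \bar A| \, |DY (x_j)| \leq C M^{-1/m} + C \eta + C \eta^{-m/2} \sqrt{V} .
\]
Fix $\eta$ and $M$ so that the first two terms on the right add up to at most $\frac14$. Then (d) follows.
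\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Since $\Var_\nu$ is bounded, it suffices to find $C_1, C_2 \geq 0$ with
\begin{equation}
	H_\eps (\nu) \geq m \log (r / \eps) - C_1 - C_2 \Var_\nu . \label{eq:induction}
\end{equation}
We prove this for all data with $r / \eps \leq 2^k$, by induction on $k$. For $k = 0$ it is trivial. For the inductive step, rescale so that $r = 1$, assume $\eps < 1$, and apply Lemma~\ref{lem:split}.

Consider the random pair $(I, j)$ with law $\int_I \varphi_j \, \rd \nu$. By (b), its entropy is at most $H_\eps (\nu) + C$. Conditioning on $j$ instead, we get
\begin{equation}
	H_\eps (\nu) + C \geq \sum_j p_j \big( \log (1 / p_j) + H_\eps (\nu_j) \big) . \label{eq:chain}
\end{equation}
For small $j$, the bracket is at least $m \log (1 / \eps) - C$ by (a). For large $j$, define $r_j$ by $1 / r_j = 1 / \ell_j + \| \Div (A \nu_j) \|$. Then $r_j \leq \frac12$, so the induction hypothesis applies to $\nu_j$. With (a), it bounds the bracket from below by
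\[
	m \log (1 / \eps) - C - m \log (\ell_j / r_j) - C_1 - C_2 \Var_{\nu_j} .
\]
We have $\log (\ell_j / r_j) \leq \ell_j \| \Div (A \nu_j) \|$, which is controlled on average by (c). Moreover $\sum_j p_j \Var_{\nu_j} = \Var_\nu - V$. So \eqref{eq:chain} yields
\[
	H_\eps (\nu) \geq m \log (1 / \eps) - C_1 - C_2 \Var_\nu + \big( C_1 p + C_2 V - C_0 \big),
\]
where $C_0$ depends only on $\cK$ and $m$. By (d), we can choose $C_1$ and $C_2$, independently of $k$, so that the last bracket is nonnegative. This proves \eqref{eq:induction}.
\end{proof}

\bigskip

\section{Concentration without monotonicity}
\label{sec:concentration}

We now return to the metric $g$, and state the argument in a form that covers both equations. The integer $q$ is the expected codimension.

\begin{proposition}
\label{prop:abstract}
Let $m = N - q \geq 1$, $0 \leq \gamma < 1$, and $\eps_i \to 0$. Let $e_i \geq 0$ be continuous functions, $K_i \geq 0$ continuous fields of symmetric endomorphisms of $TX$, and $Z_i$ nonempty closed sets. Assume that the measures $\mu_i = e_i \vol_g$ are uniformly bounded and that the following hold for large $i$.
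\begin{enumerate}
	\item[(H1)] $T_i = e_i - 2 K_i$ is divergence free, and $\tr K_i \leq C e_i$.
	\item[(H2)] For each $\gamma' > \gamma$ there is $\eta > 0$ such that, for $i$ large depending on $\gamma'$,
	\[
		2 \int \vartheta \tr K_i \leq (q + \gamma') \int \vartheta e_i \quad \text{whenever } \vartheta > 0 \text{ and } \eps_i^2 |\Delta \vartheta| \leq \eta \vartheta .
	\]
	\item[(H3)] $\mu_i (B_{\eps_i} (z)) \geq \eps_i^m / C$ for all $z \in Z_i$.
	\item[(H4)] $\int \vartheta^2 \, \rd \mu_i \leq C \eps_i^2 \int |\rd \vartheta|^2 \, \rd \mu_i$ for all Lipschitz $\vartheta$ vanishing on $Z_i$.
\end{enumerate}
Then conclusions \textup{(1)--(3)} of Main Theorem~\ref{M1} hold, with $c$ depending only on $(X, g)$ and the constants in \textup{(H1)--(H4)}.
\end{proposition}

\begin{proof}
Embed $X$ isometrically in some $\rl^n$. Regard $T_i$ as a matrix-valued measure on $\rl^n$, extended by zero in the normal directions. Its Euclidean divergence comes from the second fundamental form of $X$, so $|\Div T_i| \leq C \mu_i$. We drop the index $i$ in the first two steps.

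\emph{Step 1: averages of the stress tensor have rank at least $m$.} Let $\Pi$ be the orthogonal projection onto a subspace of $\rl^n$ of dimension $n - m + 1$. Its trace over any tangent space of $X$ is at least $(n - m + 1) - (n - N) = q + 1$. Since $K \geq 0$, we have pointwise
\begin{equation}
	\langle T, \Pi \rangle \geq (q + 1) e - 2 \tr K . \label{eq:planes}
\end{equation}
Put $\gamma' = \frac12 (1 + \gamma)$. Let $\cK$ be the set of symmetric matrices $A$ with $|A| \leq C$ and $\langle A, \Pi \rangle \geq 1 - \gamma'$ for all such $\Pi$, where $C$ is chosen so that $|T| \leq C e$. This set is compact and convex. Its elements have rank at least $m$, since their kernels cannot have dimension $n - m + 1$.

Let $\ell = R \eps$ and $k (x) = \ell^{-n} \exp \big( - \sqrt{1 + |x|^2 / \ell^2} \big)$. For $x \in \rl^n$, the function $\vartheta = k (x - \cdot)$ on $X$ satisfies $\eps^2 |\Delta \vartheta| \leq C (R^{-2} + \eps) \vartheta$. Fix $R \geq 1$ so large that (H2) applies to these functions when $\eps$ is small. Put $\tilde\mu = k * \mu$ and $\tilde T = k * T$. By \eqref{eq:planes} and (H2), the quotient $A = \tilde T / \tilde\mu$ takes values in $\cK$. Also $|\Div \tilde T| \leq C \tilde\mu$.

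\emph{Step 2: proof of} (1). Fix $x_0 \in Z$ and let $R_1 \eps \leq r \leq 1$, where $R_1 \geq 2 R$ is a large constant. Define
\[
	\varphi (x) = e^{- |x - x_0| / r}, \qquad M (r) = \int \varphi \, \rd \tilde\mu, \qquad \nu = \varphi \tilde\mu / M (r) .
\]
Then $\| \Div (A \nu) \| \leq C / r$, so Theorem~\ref{thm:entropy} gives
\begin{equation}
	H_\eps (\nu) \geq m \log (r / \eps) - C . \label{eq:lower}
\end{equation}

To bound the entropy from above, let $D$ be the Euclidean distance to $Z$. By (H3), the density of $\tilde\mu$ is at least $c \, \eps^{m - n} e^{- D / \ell}$. So the grid cube $I$ containing $x$ has $\nu (I) \geq c \, \eps^m \varphi (x) e^{- D (x) / \ell} / M (r)$. Hence
\begin{equation}
	H_\eps (\nu) \leq \log \frac{M (r)}{\eps^m} + C + \int \frac{|x - x_0|}{r} \, \rd \nu + \int \frac{D}{\ell} \, \rd \nu . \label{eq:upper}
\end{equation}
The first integral equals $r M' (r) / M (r)$. For the second, apply (H4) with $\vartheta = \sqrt{\varphi} \, D$:
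\[
	\int \varphi D^2 \, \rd \mu \leq C \eps^2 \int \varphi \, (1 + D^2 / r^2) \, \rd \mu .
\]
For $R_1$ large the last term is absorbed, and so $\int \varphi D \, \rd \mu \leq C \eps \int \varphi \, \rd \mu$. Because $r \geq 2 \ell$, the function $k * \varphi$ is comparable to $\varphi$, and $k * (\varphi D) \leq C \varphi (D + \ell)$. Thus $M (r)$ is comparable to $\int \varphi \, \rd \mu$, and the second integral in \eqref{eq:upper} is bounded.

Let $y (r) = \log (M (r) / r^m)$. Comparing \eqref{eq:lower} with \eqref{eq:upper} gives
\[
	(r y)' = y + r M' / M - m \geq - C .
\]
By (H3), $y (R_1 \eps) \geq - C$. Integrating, we get $y \geq - C$ on $[R_1 \eps, 1]$, that is, $\int \varphi \, \rd \mu \geq c \, r^m$. Euclidean and intrinsic distances on $X$ are comparable, and radii comparable to $\eps$ are covered by (H3). This proves (1).

\emph{Step 3: the limit.} Pass to a subsequence with $Z_i \to \Sigma$, $\mu_i \rightharpoonup \mu$, and $T_i \rightharpoonup S \mu$. By (H4), $\mu$ vanishes outside $\Sigma$. Estimate (1) passes to the limit: for $x \in \Sigma$ and $0 < r \leq 1$,
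\[
	\int_0^\infty e^{-t} \mu (B_{rt} (x)) \, \rd t \geq c \, r^m .
\]
Letting $r \to 0$ shows that the upper $m$-density of $\mu$ is bounded below by a positive constant at every point of $\Sigma$. Hence $\cH^m \res \Sigma \leq C \mu$.

Any fixed positive smooth function is admissible in (H2) for large $i$. Therefore, as an endomorphism of $TX$,
\begin{equation}
	S \leq 1 \quad \text{and} \quad \tr_{TX} (1 - S) \leq q + \gamma \qquad \mu\text{-almost everywhere.} \label{eq:S}
\end{equation}
As in Step 1, it follows that $S \in \cK$ almost everywhere. Also $|\Div (S \mu)| \leq C \mu$ in $\rl^n$.

We now use \cite[Proposition~3.1]{ADHR}. It states that if the divergence of a matrix-valued measure is a measure and its polar has rank at least $m$ almost everywhere, then its total variation is absolutely continuous with respect to $\cH^m$, and is $m$-rectifiable on the set where its upper $m$-density is positive. Here the total variation is comparable to $\mu$. Together with $\cH^m \res \Sigma \leq C \mu$, this proves (2).

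At $\mu$-almost every $x$, the blow-up of $S \mu$ is $\theta (x) S (x) \, \cH^m \res T_x \Sigma$, and it is divergence free. So $S (x)$ annihilates the normal space of $\Sigma$. The $q$ normal directions in $TX$ contribute exactly $q$ to the trace in \eqref{eq:S}, which leaves $\tr_{T \Sigma} (1 - S) \leq \gamma$. The identity in (3) is the limit of $\Div T_i = 0$ on $X$.
\end{proof}

\smallskip

\begin{proof}[Proof of Main Theorem~\ref{M1}]
Apply Proposition~\ref{prop:abstract} with $q = 2$, $e_i = \eps_i^{-2} e$, and $K_i = \eps_i^{-2} K$, in the notation of Section~\ref{sec:GL}. Condition (H1) follows from \eqref{eq:trK} and \eqref{eq:inner}, and (H2) from \eqref{eq:trK} and Lemma~\ref{lem:discrepancy}. Condition (H3) is Lemma~\ref{lem:pointwise}. Condition (H4) and $Z_i \neq \emptyset$ come from Lemma~\ref{lem:caccioppoli}. The bound $\Lambda$ affects only how large $i$ must be.
\end{proof}

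\medskip

\subsection{Vector-valued Allen--Cahn equations}

\begin{proof}[Proof of Main Theorem~\ref{M3}]
In the metric $\eps^{-2} g$ the equation reads $\Delta u = DW (u)$, so $|\rd u| \leq C$ by interior estimates. Put $e = |\rd u|^2 + 2 W (u)$ and $K = \rd u^* \rd u$. Then $e - 2 K$ is divergence free, which is (H1). The gradient bound gives (H3) with $q = 1$.

Choose $r_0$ so that the closed $r_0$-balls around the zeros $y_l$ of $W$ are disjoint, and so that $(y - y_l) \cdot DW (y) \geq W (y) \geq c |y - y_l|^2$ on them. Let $\chi \geq 0$ be a smooth function equal to $|y - y_l|^2$ on these balls. Outside $Z$ we have $\Delta \chi (u) \geq e$ and $|\rd (\chi (u))| \leq C e$. Testing the first inequality with $\vartheta^2$ gives (H4), and also $Z \neq \emptyset$.

On $Z$ we have $W (u) \geq c$. Hence $\Delta \chi (u) \geq e - C W (u)$ and $\chi (u) \leq C W (u)$ everywhere. If $|\Delta \vartheta| \leq \vartheta$, it follows that $\int \vartheta e \leq C \int \vartheta W (u)$. Since $2 \tr K = 2 e - 4 W (u)$, this is (H2) with $q = 1$ and some $\gamma \in [0, 1)$. Proposition~\ref{prop:abstract} now applies to $\eps^{-1} e$ and $\eps^{-1} K$.
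\end{proof}

\bigskip

\section{Nonminimal limits through bifurcation}
\label{sec:bifurcation}

A straight vortex of degree two is unstable at type II coupling, and solutions that oscillate along its axis bifurcate from it. Their tension along the axis is smaller than their energy per unit length. We place such a solution in a manifold where this difference moves the equilibrium position.

We use the notation of Section~\ref{sec:GL}, with $\lambda > 1$. For a pair $U = (\nabla, u)$, let $\cG_U \chi = (\rd \chi, i \chi u)$ be the infinitesimal gauge action. For a variation $V = (a, \psi)$, integration by parts gives
\begin{equation}
\begin{split}
	\tfrac12 E'' (U) (V, V) + \| \cG_U^* V \|_{L^2}^2 = \int & |\nabla \psi|^2 + |\rd a|^2 + |\rd^* a|^2 + \rho |a|^2 - 4 \langle a, \Im (\bar\psi \nabla u) \rangle \\
	& + \lambda (\Re \bar u \psi)^2 + (\Im \bar u \psi)^2 - \lambda w |\psi|^2 .
\end{split}
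\label{eq:hessian}
\end{equation}
Let $U_*$ be the symmetric vortex of degree two on the plane, with coordinate $z$, and let $\mathsf{H}$ be the operator of the form \eqref{eq:hessian} at $U_*$. We use the following known facts.
\begin{itemize}
	\item $U_*$ tends exponentially to the vacuum, with its derivatives. The essential spectrum of $\mathsf{H}$ is positive, and $\mathsf{H}$ has a negative direction in the angular mode of order two \cite{GS}.
	\item For every $\lambda > 1$, the vortex $U_*$ has Morse index two and is nondegenerate, meaning that $\ker \mathsf{H}$ is spanned by the two translations \cite{ND}.
\end{itemize}
So the negative eigenspace is an irreducible two-dimensional representation of $\mathrm{O} (2)$, with a single eigenvalue $- k^2$. Restrict $\mathsf{H}$ to variations that are invariant under $z \mapsto \bar z$ combined with complex conjugation. There the eigenvalues $- k^2$ and $0$ are simple, and the rest of the spectrum is positive. Denote the eigenvectors by $V_-$ and $V_1$, where $V_1 = (\iota_Y F, \nabla_Y u)$ for $Y = \partial / \partial (\Re z)$. Both decay exponentially.

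\begin{proof}[Proof of Main Theorem~\ref{M2}]
It suffices to treat $N = 4$ and take products with flat tori. Let $X = (\rl / 2 \pi \Z)^4$, with
\[
	g = \rd x^2 + \rd y^2 + e^{2 \sin x} \rd s^2 + e^{2 \cos x} \rd t^2 .
\]
The mean curvature vector of the torus $\Sigma_{x_0} = \{ x = x_0, \ y = 0 \}$ has length $|\cos x_0 - \sin x_0|$. Let $\cL$ be the pullback of the bundle of degree two on the $(x, y)$-torus.

\emph{Step 1: the reduced problem.} For a large integer $j$ and parameters
\[
	(x_0, \omega) \in Q := [0, \tfrac{\pi}{2}] \times [\tfrac34 k, \tfrac54 k],
\]
put
\[
	\eps = \omega e^{\sin x_0} / j, \qquad z = (x - x_0 + i y) / \eps, \qquad \sigma = j s .
\]
Consider fields that do not depend on $t$, have no $\rd t$ component, and are $2 \pi$-periodic in $\sigma$. We also require invariance under $\sigma \mapsto - \sigma$, and under $y \mapsto - y$ combined with conjugation. A critical point among such fields solves \eqref{eq:gl}, because the Euler--Lagrange expressions have the same symmetries.

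These fields live on a three-dimensional torus with coordinates $(z, \sigma)$. In the metric $\eps^{-2} g$, and after normalizing the volume form by a constant, the metric and volume form there are those of the flat model $|\rd z|^2 + \omega^{-2} \rd \sigma^2$, $\rd^2 z \, \rd \sigma$, up to positive factors. These factors are uniformly bounded above and below, equal $1$ at $z = 0$, and have derivatives $O (\eps)$. In particular the Sobolev embedding $H^2 \subset L^\infty$ and elliptic estimates hold uniformly in $j$.

Let $U_0$ be $U_*$, cut off to the vacuum between $|z| = 1 / \eps$ and $|z| = 2 / \eps$. Cut off $V_1$ and $V_2 := V_- \cos \sigma$ in the same region, keeping their names. Define
\[
	\tilde E (V) = E (U_0 + V) + \| \cG_{U_0}^* V \|_{L^2}^2 .
\]
By exponential decay, $\tilde E' (0) = O (\eps)$ in $L^2$.

On the flat model, \eqref{eq:hessian} shows that $\frac12 \tilde E'' (0)$ acts as $\mathsf{H} - \omega^2 \partial_\sigma^2$ on the planar components, and as the positive operator $- \Delta + \rho$ on the $\rd \sigma$ component. It has the eigenvectors $V_1$ and $V_2$, with eigenvalues $0$ and $\omega^2 - k^2$. Expanding in $\cos (l \sigma)$ shows that it is invertible on their orthogonal complement, uniformly in $\omega$.

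The same holds on the torus for large $j$, from $H^2$ to $L^2$, after projecting orthogonally to $V_1$ and $V_2$. Indeed, a normalized sequence violating the estimate would converge locally to zero, by the invertibility on the flat model. But \eqref{eq:hessian} is bounded below by $c \| V \|_{H^1}^2 - C \| V \|_{L^2 (|z| \leq C)}^2$. So the sequence would tend to zero in $H^1$, and then in $H^2$, a contradiction. Surjectivity follows from self-adjointness.

The nonlinear part of $\tilde E'$ consists of quadratic and cubic maps from $H^2$ to $L^2$ with uniform bounds. Fix a small $\alpha > 0$. For large $j$, the contraction principle gives $V = \alpha V_2 + V'$, with $V' \perp V_1, V_2$, and numbers $\Lambda_1, \Lambda_2$ such that
\begin{equation}
\begin{gathered}
	\tfrac12 \tilde E' (V) = \Lambda_1 V_1 + \Lambda_2 V_2, \\
	\| V' \|_{H^2} + |\Lambda_2 - \alpha (\omega^2 - k^2)| \leq C (\alpha^2 + \eps) .
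\end{gathered}
\label{eq:LS}
\end{equation}
For fixed $j$, these depend continuously on $(x_0, \omega) \in Q$. Put $U = U_0 + V$.

\emph{Step 2: solving the reduced problem.} Let $Y = \eps \partial_x$ and $V_Y = (\iota_Y F, \nabla_Y u)$, computed at $U$. Let $K_s$ be the diagonal entry of $K$ in the unit $s$-direction. By \eqref{eq:inner},
\[
	E' (U) V_Y = - \eps \Phi, \qquad \Phi := \int \big( (e - 2 K_s) \cos x - e \sin x \big) .
\]
Let $E_* > 0$ be the energy of $U_*$ on the flat model. Since $\| V \|_{H^2} = O (\alpha + \eps)$, we have $\Phi = E_* (\cos x_0 - \sin x_0) + O (\alpha + \eps)$. So for $\alpha$ small and $j$ large, $\Phi$ has opposite signs on the sides $x_0 = 0$ and $x_0 = \frac{\pi}{2}$ of $Q$. By \eqref{eq:LS}, $\Lambda_2$ has opposite signs on the other two sides. The Poincar\'e--Miranda theorem gives a point of $Q$ where $\Phi = \Lambda_2 = 0$.

At this point $U$ is a solution. To see this, note that $\cG_{U_0}^* \cG_U = - \Delta + \Re (\bar u_0 u)$ is uniformly invertible. Choose $\chi$ so that $\hat V = V_Y + \cG_U \chi$ satisfies $\cG_{U_0}^* \hat V = 0$. The equation for $F$ gives $\cG_{U_*}^* V_1 = 0$ on the plane, and hence $\hat V = V_1 + O (\alpha + \eps)$ in $L^2$. By gauge invariance,
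\[
	2 \Lambda_1 \langle V_1, \hat V \rangle = \tilde E' (V) \hat V = E' (U) V_Y = 0 .
\]
Thus $\Lambda_1 = 0$ and $\tilde E' (V) = 0$. Testing this with all variations $\cG_U \chi$ gives $\cG_{U_0}^* V = 0$. Therefore $E' (U) = 0$, and $U$ is smooth by elliptic regularity.

\emph{Step 3: the limit.} Let $j \to \infty$ with $\alpha$ fixed, along a subsequence with $x_0 \to x_*$. The mass of $\mu$ is comparable to $E (U)$, which is bounded above and below. As $V$ is small in $L^\infty$, the vortex set lies in $\{ |z| \leq C \}$ and meets every slice $\sigma = \mathrm{const}$. It therefore converges to $\Sigma_{x_*}$. By Lemma~\ref{lem:caccioppoli}, the energy concentrates there.

The $\rd \sigma$ component of the connection comes only from $V'$. Hence, by \eqref{eq:LS},
\[
	(\iota_{\partial_\sigma} F, \nabla_{\partial_\sigma} u) = \alpha \, \partial_\sigma V_2 + O (\alpha^2 + \eps) \quad \text{in } L^2 .
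\]
So, if $\alpha$ was chosen small enough, $\int K_s \geq c \alpha^2$ for large $j$. Along a further subsequence, $\int K_s / \int e$ converges to some $\delta > 0$. Passing to the limit in $\Phi = 0$, we obtain
\[
	\sin x_* = (1 - 2 \delta) \cos x_* .
\]
This excludes $\sin x_* = \cos x_*$. Thus the mean curvature of $\Sigma_{x_*}$ vanishes nowhere, which completes the proof.
\end{proof}

\end{document}
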